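\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\SLE}{\mathrm{SLE}}\newcommand{\dist}{\mathrm{dist}}
\newcommand{\qb}{q_\partial}\newcommand{\eps}{\epsilon}
\newcommand{\ins}{\mathrm{in}}\newcommand{\out}{\mathrm{out}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{\bfseries On the convergence of FK-Ising percolation with a boundary cluster weight to $\SLE(16/3,\rho)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
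We consider critical FK-Ising percolation in which the clusters touching a boundary arc have weight $\qb$ instead of $2$. For every $\qb\in[1,2]$ and every arc made of horizontal and vertical segments, we prove that the interface converges to $\SLE_{16/3}(\rho)$ with $\rho=\frac8{3\pi}\arctan(1-2/\qb)$. This confirms, in this range, the conformal invariance of the boundary conditions of Jacobsen and Saleur. Only the endpoints, which are the wired and free boundary conditions, were known. The proof has three ingredients:
\begin{itemize}
\item[a)] the method of Garban and Wu, which identifies the limit one excursion at a time and then glues the excursions into a Bessel process;
\item[b)] a pair of observables which count all boundary-to-boundary strands, with coefficients depending on their nesting depth;
\item[c)] the theorems of Smirnov and Chelkak--Smirnov for Dobrushin boundary conditions, applied to one strand given the others.
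\end{itemize}
We conclude with a Cardy--Carleson crossing formula, in a triangle whose shape depends on $\qb$.
\end{abstract}

\section{Introduction}

Critical FK-Ising percolation is the random cluster model on $\delta\Z^2$ with cluster weight $2$ and edge weight $p_c=\sqrt2/(1+\sqrt2)$. When one boundary arc is wired and the other is free, its interface converges to $\SLE_{16/3}$ \cite{Smi,CS,CDCHKS}. Wired and free boundary conditions belong to a one-parameter family. Take a discrete domain with boundary points $a,b,c$ in counterclockwise order, wire the arc $(ca)$, and set
\begin{equation}\label{model}
\PP[\omega]\ \propto\ p_c^{\#\text{open}}\,(1-p_c)^{\#\text{closed}}\;2^{k_{\mathrm{int}}(\omega)}\;\qb^{\,k_\partial(\omega)} .
\end{equation}
Here $k_\partial$ counts the clusters which touch $(bc)$, and $k_{\mathrm{int}}$ counts the others. The cluster of $(ca)$ is counted in neither. Thus $(ab)$ is free, and the \emph{weighted arc} $(bc)$ is free if $\qb=2$ and wired if $\qb=1$. The interface $\gamma$ from $a$ to $c$ is the boundary of the cluster of $(ca)$.

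Jacobsen and Saleur \cite{JS} predicted that every value of $\qb$ gives a conformally invariant boundary condition, and they predicted its exponents. Miller, Sheffield and Werner \cite{MSW} built the boundary conformal loop ensembles from $\SLE_\kappa(\rho)$ processes, and suggested that $\rho$ should correspond to such a reweighting of boundary-touching loops. This article proves the resulting conjecture for the FK-Ising interface, between the wired and the free value.

\begin{theorem}\label{main}
Fix $\qb\in[1,2]$ and set
\[\kappa=\frac{16}3,\qquad \rho=\frac{8}{3\pi}\arctan\Big(1-\frac2{\qb}\Big)\in\Big[-\frac23,0\Big].\]
Let $(\Omega;a,b,c)$ be a Jordan domain whose arc $(bc)$ is a finite union of horizontal and vertical segments. We allow $a=b$. Let $(\Omega^\delta;a^\delta,b^\delta,c^\delta)$ be discrete domains whose boundaries converge to $\partial\Omega$ uniformly as curves, together with the marked points. Assume that $(b^\delta c^\delta)$ is a union of lattice segments converging to those of $(bc)$. Then the interface $\gamma^\delta$ of the model \eqref{model} converges in law, for the uniform distance modulo reparametrization, to $\SLE_\kappa(\rho)$ in $\Omega$ from $a$ to $c$ with force point $b$.
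\end{theorem}

\begin{corollary}\label{cardy}
Assume in addition that $a\ne b$. Let $\Psi$ map $(\Omega;a,b,c)$ conformally onto a triangle $ABC$ with angle $\pi/4$ at $A$ and $|AC|/|AB|=\qb/\sqrt2$. If $x^\delta\in(b^\delta c^\delta)$ converges to $x$, then
\[\PP\big[(c^\delta a^\delta)\leftrightarrow(b^\delta x^\delta)\big]\longrightarrow \frac{|\Psi(x)-B|}{|C-B|}.\]
\end{corollary}

We will use the parameter $\nu\in[1/4,1/2]$ defined by
\[\qb=1+\cot(\pi\nu),\qquad\text{so that}\qquad \rho=\tfrac23-\tfrac83\nu .\]
The parameter $r$ of \cite{JS} is $4\nu$. The conformal weight $\rho(\rho+4-\kappa)/(4\kappa)$ of the force point equals $(r^2-1)/48$, which is the value predicted there.

The case $\qb=2$ is \cite{CDCHKS}. For a wired arc, convergence to $\SLE_\kappa(\kappa-6)$ is proved in \cite{KS19}, \cite[Appendix A]{BH} and \cite{GW}. The recent preprints \cite{OAI,ADHLM} treat other bulk cluster weights, with the usual boundary conditions. The model \eqref{model} is also the fuzzy Potts model conditioned to be red along $(bc)$; the unconditioned model is studied in \cite{KL}. To our knowledge, no scaling limit was known for any $\qb\in(1,2)$. Since $k_\partial$ is of order $1/\delta$, this case is not a small perturbation of the known ones.

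Let us explain the approach. In the half-plane, $\SLE_\kappa(\rho)$ is driven by the solution of
\begin{equation}\label{sde}
dW_t=\sqrt\kappa\,dB_t+\frac{\rho\,dt}{W_t-V_t},\qquad dV_t=\frac{2\,dt}{V_t-W_t}.
\end{equation}
With $\theta=V-W$, the process $\theta/\sqrt\kappa$ is a Bessel process of dimension $2-\nu$. The idea of Garban and Wu \cite{GW}, which has its origin in \cite[Appendix A]{BH}, is that the lattice model need only be understood while $\theta$ is bounded away from $0$. The remaining times, which they call dust, disappear with the cut-off. In their setting each excursion is a Dobrushin interface. Here it is not, because it feels the weighted arc from a distance. We proceed as follows.
\begin{enumerate}
\item We cut the loops at the weighted arc and sum Smirnov's phase over the resulting strands. For two choices of coefficients, the sum satisfies half of the discrete Cauchy--Riemann equations exactly (Section~\ref{s:obs}). We use Smirnov's local involution \cite{Smi}. Related observables with boundary weights were used to find integrable weights in \cite{Ikh,dGLR,IWWZ}.
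\item Given all other strands, a strand is a Dobrushin interface. This gives precompactness and the boundary behaviour along the rough wired and free arcs (Sections~\ref{s:apriori} and~\ref{s:rough}).
\item The other half of the Cauchy--Riemann equations fails only at four-arm points, so the limits are holomorphic. A summation by parts gives the boundary condition on the weighted arc (Section~\ref{s:flat}).
\item When $\theta>0$, the two limits solve a Riemann--Hilbert problem with a hypergeometric solution (Section~\ref{s:RH}).
\item This identifies the excursions of $\theta$, which we glue as in \cite{GW} (Section~\ref{s:proof}).
\end{enumerate}

\section{Preliminaries}

\subsection{A Bessel process from its excursions}

For a continuous process $\theta\ge0$ and $\eps>0$, set $S_0^\eps=0$ and
\[T_k^\eps=\inf\{t\ge S^\eps_{k-1}:\theta_t\ge2\eps\},\qquad S_k^\eps=\inf\{t\ge T_k^\eps:\theta_t\le\eps\}.\]
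We call $Z$ a (local) martingale on $[T,S]$ if its increments over this interval form one. The next lemma is a version of \cite[Lemma 2.1]{GW}.

\begin{lemma}\label{glue}
Suppose that $\{t:\theta_t=0\}$ has zero Lebesgue measure almost surely. Suppose that, for a sequence $\eps\to0$ and all $k$, the process $\theta_t-\int^t(\rho+2)\theta_s^{-1}ds$ is a local martingale on $[T_k^\eps,S_k^\eps]$ with bracket $\kappa\,dt$. Then $\theta/\sqrt\kappa$ is a Bessel process of dimension $1+2(\rho+2)/\kappa$.
\end{lemma}

\begin{proof}
Let $h_\eps(x)=x^2\chi(x/\eps)$, where $\chi$ is smooth, vanishes on $[0,2]$ and equals $1$ on $[3,\infty)$. Put $L=\frac\kappa2\partial_x^2+\frac{\rho+2}x\partial_x$. Outside the intervals $[T^\eps_k,S^\eps_k]$ we have $\theta\le2\eps$. Hence $h_\eps(\theta_t)-\int_0^tLh_\eps(\theta_s)ds$ is a local martingale for all times, with bracket $\kappa\int_0^t h_\eps'(\theta_s)^2ds$. The functions $Lh_\eps$ are uniformly bounded and converge to $\kappa+2\rho+4$ on $(0,\infty)$. By localization and dominated convergence, $\theta_t^2-(\kappa+2\rho+4)t$ is a local martingale with bracket $4\kappa\int_0^t\theta_s^2ds$. This characterizes $\theta^2/\kappa$ as a squared Bessel process.
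\end{proof}

\subsection{The loop representation}

We use the discrete Dobrushin domains of \cite[Section 2.1]{CS}, slits included. Medial edges are oriented with the primal vertex on their left, and $u_e$ is the unit direction of the edge $e$. A configuration gives a family of loops and the path $\gamma$. Paths are drawn as simple curves inside the domain. By Beurling's estimate, lattice-scale changes of the boundary move conformal coordinates by $o(1)$, and we ignore them.

A \emph{pin} is the midpoint of a lattice edge which leaves the domain from a vertex of $(bc)$. It is a medial vertex with one incoming and one outgoing edge. The loops through pins are exactly the outer boundaries of the clusters counted by $k_\partial$. Therefore a loop has weight $\sqrt2$ if it visits no pin, and weight
\[\mu:=\qb/\sqrt2\]
otherwise. Given an initial segment of $\gamma$, the model in the slit domain is again of the form \eqref{model}, with the pins that lie beyond the last visited one.

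Given all other edges, an edge is open with probability $p_c$ if its endpoints are already connected. This probability is $p_c/(p_c+\qb(1-p_c))$ if they lie in two different clusters which both touch $(bc)\cup(ca)$, and $p_c/(p_c+2(1-p_c))$ otherwise. Since $1\le\qb\le2$, Holley's criterion gives the following.

\begin{lemma}\label{compare}
Given the edges outside a subgraph, the law inside lies stochastically between the two ordinary FK-Ising measures obtained by taking $\qb=2$ and $\qb=1$. All the conditional probabilities of single edges lie in $[2/5,3/5]$.
\end{lemma}

\subsection{Crossing estimates}

\begin{theorem}\label{inputs}
Ordinary critical FK-Ising percolation has the following properties.
\begin{enumerate}
\item[(a)] \cite[Theorem 1.1]{CDCH} If two opposite sides of a discrete quad are at extremal distance at most $L$, then an open path joins them with probability at least $c(L)>0$, for all boundary conditions. The same holds for dual paths.
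\item[(b)] \cite[Theorem C]{CS} Consider discrete quads with alternating wired and free sides, converging in the Carath\'eodory sense. The probability of an open path between the wired sides converges to an explicit function of their limiting extremal distance $L$, and this function is $O(e^{-\pi L/2})$. The same holds for dual paths between the free sides.
\item[(c)] \cite{Wu} The alternating four-arm exponent is $35/24$. In particular, in a box of radius $2R$, four alternating arms go from radius $r\ge\delta$ to radius $R$ with probability at most $C(r/R)^{4/3}$.
\end{enumerate}
\end{theorem}

The two-scale form of (c) is the one obtained by multiplying the SLE estimate of \cite{Wu} over annuli of a large fixed ratio, using the quasi-multiplicativity of \cite{CDCH}.

\begin{lemma}\label{four}
The bound in (c) holds under \eqref{model}, for boxes inside the domain.
\end{lemma}

\begin{proof}
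Condition on the edges outside the box. The law inside has density $Y/\phi[Y]$ with respect to the free FK-Ising measure $\phi$. The function $Y$ depends only on the connections between boundary vertices of the box. It is increasing, since opening an edge multiplies it by $1$, $2/\qb$ or $2$.

Let $\Lambda$ be the box of radius $R$, and let $O$ be the event that an open circuit surrounds $\Lambda$. Given the innermost such circuit, $Y$ has the same law as if all edges on and inside the circuit were open. Hence
\[\phi[Y\mid\omega_\Lambda]\le\phi[Y\mid \omega_\Lambda\equiv1]\le\phi[Y\mid O]\le\phi[Y]/\phi[O].\]
By (a), the density on $\Lambda$ is bounded.
\end{proof}

\subsection{The Dobrushin observable}

Let $D$ be an ordinary Dobrushin domain. Fix an argument for the direction of the first edge, and extend it along the interface to a function $\vartheta$ by adding the turns $\pm\pi/2$. For a medial vertex $v$, put
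\[f_D(v)=\frac12\sum_{e\sim v}\E\big[\mathbf 1_{e\in\gamma}\,e^{-i\vartheta(e)/2}\big].\]
This is a martingale when $\gamma$ is explored from either end, until $\gamma$ reaches $v$. Let $\Phi$ map $D$ conformally onto $\R\times(0,1)$, sending the two ends of $\gamma$ to $\mp\infty$.

\begin{theorem}[{\cite{Smi}, \cite[Theorems 3.12 and 4.3]{CS}}]\label{CSthm}
Let $d=\dist(v,\partial D)$. Then $|f_D(v)|\le C(\delta/d)^{1/2}$, and
\[|f_D(v)-f_D(v')|\le C\delta^{1/2}|v-v'|\,d^{-3/2}\qquad\text{for }|v-v'|\le d/2 .\]
Moreover, there is a constant $C_0>0$ such that
\[\delta^{-1/2}f_D(v)=\pm C_0\sqrt{\Phi'(v)}+o(1)\qquad\text{as }\delta\to0,\]
uniformly over the domains with $B(v,r)\subset D\subset B(v,R)$, for fixed $r$ and $R$.
\end{theorem}

The sign is not specified in this statement. We will average over domains, so we need to follow it.

\begin{lemma}\label{sign}
Let $z\neq0$ and $x=px'+(1-p)x''$ with $p\in[2/5,3/5]$. If each of $x,x',x''$ is within $|z|/10$ of $z$ or of $-z$, then all three are close to the same point.
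\end{lemma}

\begin{proof}
If $x'$ and $x''$ were close to opposite points, then $|x|\le3|z|/10$.
\end{proof}

\subsection{Convergence of curves}\label{s:curves}

In the setting of Theorem~\ref{main}, choose conformal maps $\phi^\delta:(\Omega^\delta;a^\delta,c^\delta)\to(\HH;0,\infty)$ converging to a map $\phi$, and put $x_0=\phi(b)\ge0$. By Rad\'o's theorem, the inverse maps converge uniformly up to the boundary.

The interfaces satisfy Condition C2 of Kemppainen and Smirnov \cite{KS17}, which asks that an unforced crossing of a quad of large modulus has conditional probability at most $1/2$. Indeed, such a quad has both of its boundary sides on the left of the tip, or both on the right. A crossing by $\gamma^\delta$ produces a dual crossing in the first case and an open crossing in the second. These events are monotone. So Lemma~\ref{compare} reduces the bound to the ordinary model, where it follows from Theorem~\ref{inputs}(a) as in \cite[Section 4.1]{GW}.

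Condition C2 has the following consequences.

\begin{theorem}[{\cite[Theorem 1.5, Corollary 1.7]{KS17}, \cite[Lemmas 2.5 and 2.9]{GW}}]\label{KSthm}
The curves $\gamma^\delta$ are tight. Along a subsequence $\delta_n$, the curves $\eta^n=\phi^{\delta_n}(\gamma^{\delta_n})$, parametrized by capacity, and their driving functions $W^n$ converge jointly in law, locally uniformly, to a continuous curve $\eta$ and its driving function $W$. The curve $\eta$ almost surely misses any fixed point of $\R\setminus\{0\}$. Let $(g_t)$ be its Loewner maps, and define
\[x_t=\max\big(\{x_0\}\cup(\eta[0,t]\cap\R)\big),\qquad V_t=g_t(x_t^+),\qquad\theta=V-W .\]
Then
\begin{equation}\label{Veq}
V_t=x_0+\int_0^t\frac{2\,ds}{\theta_s}.
\end{equation}
\end{theorem}

Identity \eqref{Veq} rests on a deterministic lemma of Miller and Sheffield \cite[Lemma 3.3]{MS}.

\section{Convergence of the observables}

We call a sequence of uniformly bounded discrete domains $(\Omega^n;a^n,b^n,c^n)$, of mesh $\delta=\delta_n\to0$, \emph{admissible} if the following two conditions hold.
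\begin{itemize}
\item There are conformal maps $\phi^n:\Omega^n\to\HH$ with $\phi^n(c^n)=\infty$, converging in the Carath\'eodory sense to a conformal map $\phi$. Moreover $\phi^n(a^n)\to W$ and $\phi^n(b^n)\to V$, where $W<V$.
\item For all but finitely many $u>V$, the point $\phi^{-1}(u)$ has a neighbourhood in which, for large $n$, the boundary of $\Omega^n$ is a single horizontal or vertical segment of the weighted arc.
\end{itemize}
The wired and free arcs may be arbitrarily rough. Put
\[H(w;W,V)=(w-V)^{-1/2}\;{}_2F_1\Big(-\frac12,\frac34;1-\nu;\frac{V-W}{w-W}\Big).\]
The goal of this section is the following statement about the observable $F_1$ defined in \eqref{F12}.

\begin{proposition}\label{conv}
There is a constant $C_1>0$, depending only on $\qb$, with the following property. For every admissible sequence and all medial vertices $v^n$ converging to an interior point $z$,
\[\delta^{-1/2}F_1(v^n)=\pm C_1\,\phi'(z)^{1/2}H(\phi(z);W,V)+o(1).\]
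\end{proposition}

\subsection{Strands and their observables}\label{s:obs}

Cut $\gamma$ and the loops at the pins. We obtain loops without pins, and disjoint oriented paths which we call \emph{strands}. We write $\gamma_p$ for the strand with initial edge $p$, and $\gamma_a$ for the strand that starts at $a$.

Order the ends of the strands along the boundary from $a$ to $c$. Initial and terminal ends alternate. A strand is \emph{forward} if it ends after it starts in this order, and \emph{backward} otherwise. Its \emph{depth} is the number of other strands whose two ends enclose it. Forward strands are those of even depth. The path $\gamma$ consists of forward strands, and each loop with pins contains exactly one backward strand. So the weight of a configuration is
\begin{equation}\label{weight}
\sqrt2^{\,\#\text{loops without pins}}\;\mu^{\#\text{backward strands}} .
\end{equation}

When all edges are open, $\gamma$ visits all pins in order. Its angle $\vartheta$ then gives a \emph{reference angle} to each end. In a general configuration, we start $\vartheta$ on each strand from the reference angle and add the turns. By the theorem of turning tangents,
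\begin{equation}\label{turn}
\begin{gathered}
\text{a forward strand ends with the reference angle,}\\
\text{a backward strand ends with the reference angle plus }2\pi .
\end{gathered}
\end{equation}
Put $X_p(e)=\mathbf 1_{e\in\gamma_p}e^{-i\vartheta(e)/2}$. For a function $F$ on medial edges, we write $F(v)=\frac12\sum_{e\sim v}F(e)$.

Set
\[\alpha=2/\qb-1=\tan\pi(\nu-\tfrac14),\qquad \beta=\qb-1=\tan\pi(\tfrac12-\nu),\]
and define multipliers by
\[m_0=m_0'=1,\qquad m_{k+1}=-i\alpha\,m'_k,\qquad m'_{k+1}=i\beta\,m_k .\]
They are real for even $k$ and imaginary for odd $k$. They are bounded by $1$ in modulus, and they are summable because $\alpha\beta\le3-2\sqrt2$.

Call a strand other than $\gamma_a$ \emph{inner} if $\gamma_a$ encloses it, and \emph{outer} otherwise. With $k(p)$ the depth of $\gamma_p$, define
\[F_a=\E[X_a],\qquad F_\ins=\E\sum_{\gamma_p\text{ inner}}m'_{k(p)-1}X_p,\qquad F_\out=\E\sum_{\gamma_p\text{ outer}}m_{k(p)}X_p,\]
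\begin{equation}\label{F12}
F_1=F_a+F_\out-i\alpha F_\ins,\qquad F_2=-F_a+F_\ins+i\beta F_\out .
\end{equation}
Then $F_1=\E\sum_pm_{k(p)}X_p$. Exploring $\gamma$ changes neither the depths nor the angles of the remaining strands. So $F_1(v)$, computed in the slit domains, is a martingale as long as $v$ stays inside them.

The function $F_2$ has the same form for a second order, in which $a$ is moved after $c$ and its reference angle is increased by $2\pi$. In that order $\gamma_a$ is backward and $X_a$ changes sign. Inner strands lose one unit of depth and outer strands gain one. Both \eqref{weight} and \eqref{turn} remain valid, the former up to a constant factor. The backward strands are now those of even depth, and $F_2=\E\sum_pm'_{k(p)}X_p$ with the new depths and angles.

\begin{lemma}\label{local}
For $j=1,2$ and every interior medial vertex $v$,
\begin{gather}
\sum_{e\text{ entering }v}u_eF_j(e)=\sum_{e\text{ leaving }v}u_eF_j(e),\label{CR}\\
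\Big|\sum_{e\sim v}u_e^2F_j(e)\Big|\le4\,\PP[\text{two different strands visit }v].\label{defect}
\end{gather}
\end{lemma}

\begin{proof}
We treat both observables at once, each in its own order, and write $m_k$ for its multipliers. In both cases, $m_{k+1}=-i\alpha m_k$ if depth $k$ is forward, and $m_{k+1}=i\beta m_k$ if it is backward.

Let $\lambda=e^{i\pi/4}$. On $\gamma_p$ we have $u_eX_p(e)=e^{i\vartheta(e)/2}$. Suppose a strand enters $v$ with $e^{i\vartheta/2}=\xi$. Its contribution to the difference of the two sides of \eqref{CR} is its multiplier times $\xi(1-\lambda)$ for a left turn, and its multiplier times $\xi(1-\bar\lambda)$ for a right turn. We will use the identity
\[(1+i)(1-\bar\lambda)=-\sqrt2\,(1-\lambda)\]
and its conjugate. Pair the configurations $\omega,\omega'$ which differ only at $v$.

\emph{One strand.} In $\omega$, a strand and a loop without pins visit $v$. In $\omega'$ they are merged. Then $\PP[\omega]=\sqrt2\,\PP[\omega']$, and the multiplier does not change. Suppose the strand turns left in $\omega$. In $\omega'$ it turns right twice, and its second entrance has angle $\vartheta+\pi$. The total is proportional to $\sqrt2(1-\lambda)+(1+i)(1-\bar\lambda)=0$. A right turn gives the conjugate identity.

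\emph{Two strands.} Let their ends be $p_1<p_2<p_3<p_4$. In $\omega$ they join $p_1p_2$ and $p_3p_4$, and have a common depth $k$. In $\omega'$ they join $p_1p_4$ at depth $k$ and $p_2p_3$ at depth $k+1$. The four branches leave $v$ in counterclockwise order, so passing from one branch to the next is a right turn. Let $\vartheta_l$ be the angle at which the branch from $p_l$ enters $v$.

If depth $k$ is forward, the branches from $p_1$ and $p_3$ enter $v$. They turn right in $\omega$ and left in $\omega'$. Applying \eqref{turn} at $p_4$ gives $\vartheta_3=\vartheta_1+\pi$, and \eqref{weight} gives $\PP[\omega']=\mu\PP[\omega]$. The total is
\[\PP[\omega]\,e^{i\vartheta_1/2}(1-\lambda)\big(-\sqrt2\,m_k+\mu(m_k+im_{k+1})\big).\]
It vanishes because $\alpha=\sqrt2/\mu-1$.

If depth $k$ is backward, the branches from $p_2$ and $p_4$ enter $v$. They turn left in $\omega$ and right in $\omega'$. Applying \eqref{turn} at $p_1$ gives $\vartheta_2=\vartheta_4-\pi$, and $\PP[\omega]=\mu\PP[\omega']$. The total is
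\[\PP[\omega']\,e^{i\vartheta_4/2}(1-\bar\lambda)\big(-\sqrt2\,\mu m_k+m_k-im_{k+1}\big).\]
It vanishes because $\beta=\sqrt2\mu-1$. This proves \eqref{CR}.

Up to a factor of modulus one, the sum in \eqref{defect} is the sum of $F_j$ over entering edges minus its sum over leaving edges. The one-strand pairs cancel in it, by the conjugate of the first computation. Only the two-strand pairs remain.
\end{proof}

\subsection{A priori estimates}\label{s:apriori}

Let $\mathcal G_p$ be the $\sigma$-field generated by the strands other than $\gamma_p$. It determines the other end of $\gamma_p$, and hence all the multipliers and the number of backward strands. The other strands leave to $\gamma_p$ a domain $D_p$ with a wired arc on its left and a free arc on its right. By \eqref{weight}, given $\mathcal G_p$, the strand $\gamma_p$ is the \emph{ordinary} Dobrushin interface of $D_p$. Put $f_p(v)=\E[X_p(v)\mid\mathcal G_p]$.

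Fix $v$ and let $d=\dist(v,\partial\Omega^n)\vee\delta$. Let $r_p$ be the minimum of $d$ and the distance from $v$ to the strands other than $\gamma_p$. Define the event
\[N_p=\{\dist(v,\gamma_p)\le r_p/2\}.\]

\begin{lemma}\label{key}
For all events $E_p\in\mathcal G_p$,
\[\E\sum_p\mathbf 1_{E_p}|f_p(v)|\le C\Big(\frac\delta d\Big)^{1/2}\;\PP\Big[\bigcup_p(E_p\cap N_p)\Big]^{3/5}.\]
\end{lemma}

\begin{proof}
We first claim that
\[|f_p(v)|\le C\Big(\frac\delta{r_p\vee\delta}\Big)^{1/2}\,\PP[N_p\mid\mathcal G_p].\]
This is clear if $r_p\le100\delta$, since $X_p(v)=0$ outside $N_p$. Otherwise, explore $\gamma_p$ until it comes within distance $r_p/2$ of $v$, and apply Theorem~\ref{CSthm} in the slit domain.

At most two of the events $N_p$ occur. On $N_p$, the number $r_p$ equals $r_*$, the minimum of $d$ and the distance from $v$ to the second closest strand. Two strands close to $v$ produce four alternating arms. So Lemma~\ref{four} gives
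\begin{equation}\label{rstar}
\PP[r_*\le r]\le C(r/d)^{4/3}\qquad(r\ge\delta).
\end{equation}
Since $5/4<4/3$, the $L^{5/2}$ norm of $(r_*\vee\delta)^{-1/2}$ is at most $Cd^{-1/2}$. H\"older's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{compact}
Let $F$ be one of $F_a,F_\ins,F_\out$. Then $|F(v)|\le C(\delta/d)^{1/2}$, and the functions $\delta^{-1/2}F$ are equicontinuous on compact subsets of the limiting domain.
\end{lemma}

\begin{proof}
The bound follows from Lemma~\ref{key}. Let $v,v'$ be close, and put $r=|v-v'|^{1/2}$. Let $E_p$ be the event that no strand other than $\gamma_p$ meets $B(v,r)$. By Lemma~\ref{key} and \eqref{rstar}, the complementary events contribute $O(\delta^{1/2}r^{4/5})$ to $F(v)$ and to $F(v')$.

On $E_p$, explore $\gamma_p$ until it enters $B(v,r/2)$. At most one $p$ has both $E_p$ and such an entrance. By Theorem~\ref{CSthm}, these terms contribute $O(\delta^{1/2}|v-v'|r^{-3/2})$ to $F(v)-F(v')$.
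\end{proof}

From now on we fix an admissible sequence, and pass to a subsequence along which the three functions $\delta^{-1/2}F$ converge. For each subscript $\bullet$, write the limit of $\delta^{-1/2}F_\bullet$ as $\phi'(z)^{1/2}U_\bullet(\phi(z))$. By Koebe's theorem,
\begin{equation}\label{growth}
|U_\bullet(w)|\le C(\Im w)^{-1/2}\qquad(w\in\HH).
\end{equation}
Balls centred at real points will always refer to the coordinate $\phi^n$.

\begin{lemma}\label{arms}
Let $u<V$ with $u\neq W$. Then
\[\limsup_n\PP[\text{a strand meets }B(u,r)]\le Cr^{1/2},\qquad \limsup_n\PP[\text{two strands meet }B(u,r)]\le Cr,\]
locally uniformly in $u$. Moreover,
\[\limsup_n\PP[\text{a strand other than }\gamma_a\text{ meets }B(W,r)]\le Cr^{1/2}.\]
\end{lemma}

\begin{proof}
Let $Q$ be a discrete approximation of the half-annulus around $u$ with radii $r$ and $r_0$, where $r_0$ is small and fixed (see \cite[Section 2.5]{GW}). The extremal distance between its circular sides tends to $\pi^{-1}\log(r_0/r)$. By Theorem~\ref{inputs}(b), the following two probabilities are at most $Cr^{1/2}$ in the limit:
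\begin{itemize}
\item that of a dual crossing between the circular sides, when these are free and the straight sides are wired;
\item that of an open crossing between the circular sides, when these are wired and the straight sides are free.
\end{itemize}
A strand that meets $B(u,r)$ produces both a dual and an open crossing of $Q$. So Lemma~\ref{compare} gives the first bound.

For the second bound, reveal the strands in the order of their first ends, until one of them meets $B(u,r)$. The strand $\gamma_a$ comes first, and each strand comes after those that enclose it. Consider the faces into which the revealed strands cut the domain. Apart from the weighted arc, the boundary of each face is therefore entirely wired or entirely free. At most two faces meet $B(u,r)$, since only the last strand enters this ball.

In a wired face, a further strand that meets $B(u,r)$ produces a dual crossing of $Q$ inside the face. By Lemma~\ref{compare}, the law in the part of $Q$ inside the face dominates the first measure above, conditioned on all edges of $Q$ outside the face being open. So this crossing has conditional probability at most $Cr^{1/2}$ in the limit. In a free face we use the second measure, conditioned on those edges being closed. This proves the second bound.

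For the last bound, reveal $\gamma_a$ and apply the same argument to its two faces.
\end{proof}

\subsection{Holomorphicity and the weighted arc}\label{s:flat}

\begin{lemma}\label{flat}
The functions $U_1,U_2$ are holomorphic in $\HH$ and extend analytically across $(V,\infty)$. On this interval, $U_1$ is real and $U_2$ is imaginary.
\end{lemma}

\begin{proof}
Let $\psi$ be a smooth function supported in a small disc. The disc is either inside the domain or centred at a flat point of the weighted arc. In the second case we rotate so that the domain lies above a horizontal segment, and we take $\psi$ real on the line of pins.

Multiply \eqref{CR} by $\psi(v)$ and sum by parts:
\begin{equation}\label{parts}
\sum_eu_eF_j(e)\big(\psi(\text{head of }e)-\psi(\text{tail of }e)\big)=B_j .
\end{equation}
Here $B_j$ is the sum over the pins of $\psi$ times the incoming minus the outgoing value of $u_eF_j(e)$. The increment of $\psi$ along $e$ is $\frac\delta{\sqrt2}(u_e\partial\psi+\bar u_e\bar\partial\psi)+O(\delta^2)$, and $|F_j(e)|\le1$. By \eqref{defect} and \eqref{rstar}, the terms containing $\partial\psi$ sum to
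\[O(1)+O\Big(\delta\sum_v(\delta/d)^{4/3}\Big)=O(1).\]
Hence the left side of \eqref{parts} equals $\frac\delta{\sqrt2}\sum_vF_j(v)\bar\partial\psi(v)+O(1)$.

Let $\tilde F_j=\lim\delta^{-1/2}F_j$. The bound of Lemma~\ref{compact} is integrable up to the segment. So $\delta^{1/2}B_j$ converges to a positive constant times $\int\tilde F_j\bar\partial\psi$. For an interior disc $B_j=0$, and $\tilde F_j$ is holomorphic by Weyl's lemma.

For a boundary disc, we compute $B_j$ strand by strand. Up to a common multiple of $2\pi$, the reference angles at a pin are $-\pi/4$ (incoming) and $\pi/4$ (outgoing). By \eqref{turn}, a strand from $p$ to $p'$ contributes its multiplier times
\begin{align*}
e^{-i\pi/8}\psi(p')-e^{i\pi/8}\psi(p)&=-2i\sin(\tfrac\pi8)\,\psi(p)+O(|\psi(p)-\psi(p')|)&&\text{if it is forward,}\\
-e^{-i\pi/8}\psi(p')-e^{i\pi/8}\psi(p)&=-2\cos(\tfrac\pi8)\,\psi(p)+O(|\psi(p)-\psi(p')|)&&\text{if it is backward.}
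\end{align*}
Strands of the same depth span disjoint boundary intervals, and the multipliers are summable. So the error terms add up to $O(1)$.

For $F_1$, forward strands have real multipliers and backward strands have imaginary ones. Thus $\Re B_1=O(1)$. For $F_2$ the roles are exchanged, and $\Im B_2=O(1)$. We obtain
\[\Re\int\tilde F_1\bar\partial\psi=0,\qquad\Re\int i\tilde F_2\bar\partial\psi=0 .\]
These identities say that the Schwarz reflections of $\tilde F_1$ and $i\tilde F_2$ are weakly holomorphic in the disc. This proves the claim at the flat points.

At each of the finitely many other points, the reflected functions $U_1$ and $iU_2$ have an isolated singularity. By \eqref{growth}, their mean modulus on a circle of radius $r$ is $O(r^{-1/2})$. So the singularity is removable.
\end{proof}

\subsection{The wired and free arcs}\label{s:rough}

\begin{lemma}\label{rough}
Let $w=u+iy$ and let $y\to0$. Locally uniformly in $u$,
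\begin{align*}
\Re U_a,\ \Re U_\out,\ U_\ins&\longrightarrow0\qquad\text{for }u<W,\\
\Im U_a,\ \Im U_\ins,\ U_\out&\longrightarrow0\qquad\text{for }W<u<V .
\end{align*}
\end{lemma}

\begin{proof}
Let $v$ be the medial vertex closest to $(\phi^n)^{-1}(w)$, and put $R=y^{9/10}$. Let $E_p$ be the event that no strand other than $\gamma_p$ meets $B(u,R)$. For small $y$, two strands meet $B(u,R)$ on $E_p^c\cap N_p$. By Lemmas~\ref{key} and~\ref{arms}, the events $E_p^c$ contribute $O(y^{-1/2}R^{3/5})=O(y^{1/25})$ to each limit $U_\bullet(w)$.

On $E_p$, explore $\gamma_p$ until it enters $B(u,R/2)$. At most one $p$ has both $E_p$ and such an entrance, and this happens with limiting probability $O(R^{1/2})$. No strand then separates $\gamma_p$ from the boundary near $u$. If $u<W$, it follows that $\gamma_p$ is $\gamma_a$ or an outer strand of depth $0$. If $u>W$, it is $\gamma_a$ or an inner strand of depth $1$. In each case its coefficient in $F_a$, $F_\ins$ or $F_\out$ is $1$.

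Let $\Phi$ be the strip map of the slit domain, in the coordinate $\phi^n$. It extends by reflection to a univalent function on $B(u,R/3)$, with values in a strip of width $2$. By Koebe's estimates,
\[|\Phi'(u)|\le C/R,\qquad \Phi'(w)=\Phi'(u)\big(1+O(y/R)\big).\]
The number $\Phi'(u)$ is negative if $u<W$ and positive if $u>W$. So $\pm\sqrt{\Phi'(w)}$ is within $O(yR^{-3/2})$ of $i\R$ in the first case, and of $\R$ in the second. By Theorem~\ref{CSthm}, the total error is $O(R^{1/2}\cdot yR^{-3/2})=O(y^{1/10})$.
\end{proof}

\begin{lemma}\label{tip}
Let $w=W+iy$ and let $y\to0$. Then
\[|U_\ins(w)|+|U_\out(w)|=O(y^{-1/5}),\qquad (w-W)\,U_a(w)^2\to C_0^2/\pi .\]
\end{lemma}

\begin{proof}
Choose $v$ as before. For $p\neq a$, the event $N_p$ implies that $\gamma_p$ meets $B(W,Cy)$. So Lemmas~\ref{key} and~\ref{arms} bound $U_\ins$ and $U_\out$ by $Cy^{-1/2}y^{3/10}$.

Put $R=y^{1/2}$, and let $E$ be the event that no strand other than $\gamma_a$ meets $B(W,R)$. Its complement has limiting probability $O(R^{1/2})$, and contributes $o(y^{-1/2})$ to $U_a(w)$.

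Consider a Dobrushin domain $D\subset\Omega^n$ whose interface starts at $a^n$, and which agrees with $\Omega^n$ in $B(W,R/3)$. The function $\Im\Phi-\pi^{-1}\arg(\,\cdot-\phi^n(a^n))$ is bounded and vanishes on the diameter of this half-disc. Hence $\Phi'(w)=\frac1{\pi(w-W)}+O(1/R)$ for large $n$. By Theorem~\ref{CSthm},
\begin{equation}\label{pm}
\delta^{-1/2}f_D(v)=\pm\,C_0\,\phi'(v)^{1/2}\big(\pi(w-W)\big)^{-1/2}\big(1+O(y/R)\big)+o(1).
\end{equation}
It remains to show that, for fixed small $y$ and large $n$, the sign is the same for all domains $D=D_a$ which occur on $E$.

Fix a simple primal path $\Lambda$ in $B(W,3R/4)\setminus B(W,R/2)$ which joins the wired arc to the free arc, and meets them only at its ends. Consider the configuration of $D$ in which $\Lambda$ is open and all other edges on the far side of $\Lambda$ from $a^n$ are closed. Explore its interface backwards from the target. It follows the wired arc and then $\Lambda$, until it reaches the free arc. The remaining domain $D_\Lambda$ is the near side of $\Lambda$, with $\Lambda$ wired. It does not depend on $D$.

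At each step which is not forced, the observable is a convex combination of its two possible next values, with weights in $[2/5,3/5]$. All three domains satisfy \eqref{pm}. By Lemma~\ref{sign}, the sign never changes. So the sign of $D$ is that of $D_\Lambda$.
\end{proof}

\subsection{Identification of the limit}\label{s:RH}

\begin{proof}[Proof of Proposition~\ref{conv}]
By \eqref{F12}, Lemmas~\ref{flat} and~\ref{rough}, and Schwarz reflection, the pair $(U_1,U_2)$ extends analytically across $\R\setminus\{W,V\}$. Its boundary values have the following form, with $x,y$ real:
\[i\,(x+y,\,-x+i\beta y)\ \text{ on }(-\infty,W),\qquad (x-i\alpha y,\,-x+y)\ \text{ on }(W,V),\qquad (x,\,iy)\ \text{ on }(V,\infty).\]
Put
\[G=U_1+U_2,\qquad P=\frac{\beta(1+i\alpha)}{\alpha+\beta}\,G-U_2 .\]
At each singular point, the table gives two independent combinations of $U_1$ and $U_2$, and the lines in which they take their boundary values. In the last column, $h$ denotes a function which is holomorphic at that point.
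\[
\begin{array}{c|c|c|c|c}
\text{point}&\text{function}&\multicolumn{2}{c|}{\text{lines on the two adjacent intervals}}&\text{local form}\\\hline
W&P&i\R\text{ on }(-\infty,W)&\R\text{ on }(W,V)&(w-W)^{-1/2}h\\
W&G&i(1+i\beta)\R&(1-i\alpha)\R&(w-W)^{3/4}h\\\hline
V&U_2&\R\text{ on }(W,V)&i\R\text{ on }(V,\infty)&(w-V)^{-1/2}h\\
V&U_1+i\alpha U_2&(1-i\alpha)\R&\R&(w-V)^{1/4-\nu}h\\\hline
\infty&U_1&i\R\text{ on }(-\infty,W)&\R\text{ on }(V,\infty)&w^{-1/2}h\\
\infty&\beta U_1+iU_2&(1+i\beta)\R&\R&w^{-1/2-\nu}h
\end{array}
\]
We justify the last column. Recall that $\arctan\alpha=\pi(\nu-\frac14)$ and $\arctan\beta=\pi(\frac12-\nu)$. After division by the stated power, each function therefore takes values in one line on both intervals. It extends by reflection to a punctured neighbourhood of the point. Integrating \eqref{growth} over circles shows that the singularity is removable, except that a simple pole is still possible in the case of $G$. Such a pole would make $|G(W+iy)|$ of order $y^{-1/4}$. But $G=(1+i\beta)U_\out+(1-i\alpha)U_\ins$, so Lemma~\ref{tip} excludes it. The same lemma gives $(w-W)P(w)^2\to C_0^2/\pi$, and in particular $P\ne0$.

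The functions $U_1,U_2$ are linearly independent. Otherwise $G$ is a multiple of $P$, and so $G=0$, because their exponents differ modulo $1$. Then $U_2$ and $U_1+i\alpha U_2$ are nonzero and proportional. This is impossible for the same reason.

Let $\mathcal W=U_1U_2'-U_2U_1'$. By the table, the function
\[(w-W)^{3/4}(w-V)^{5/4+\nu}\,\mathcal W(w)\]
is holomorphic near every point of $\overline\HH\cup\{\infty\}$. It is imaginary on $(V,\infty)$, and hence on the whole boundary by analyticity. So it is a constant, and this constant is not zero. In particular, all six functions $h$ are nonzero at their singular points.

The functions $U_1,U_2$ solve the equation
\[U''-\frac{\mathcal W'}{\mathcal W}\,U'+\frac{U_1'U_2''-U_2'U_1''}{\mathcal W}\,U=0 .\]
Its coefficients are meromorphic on $\overline\HH\cup\{\infty\}$ and real on the boundary, so they are rational. The equation is Fuchsian, with singular points $W,V,\infty$ only and with the exponents of the table. Such an equation is determined by its exponents \cite[\S10.7]{WW}. Its solutions of the form $w^{-1/2}h$ at infinity are the multiples of $H$.

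Finally, the connection formula for ${}_2F_1$ gives, as $w\to W$,
\[(w-W)H(w)^2\to K^2,\qquad K=\frac{\Gamma(1-\nu)\Gamma(5/4)}{\Gamma(3/4)\Gamma(3/2-\nu)}>0 .\]
Comparing with Lemma~\ref{tip}, we get $U_1=\pm C_1H$ with $C_1=C_0/(K\sqrt\pi)$. This holds for every subsequential limit.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

\subsection{General setup}

Take a subsequence as in Theorem~\ref{KSthm}, and couple the curves so that $(\eta^n,W^n)\to(\eta,W)$ almost surely. Let $g^n_t$ be the Loewner maps of $\eta^n$. Let $x_t^n\in\R$ be the image of the boundary point next to the last pin visited before time $t$, or the image of $b^{\delta_n}$ if no pin has been visited. Put $V_t^n=g_t^n(x_t^n)$ and $\theta^n=V^n-W^n$.

\subsection{Convergence of the force point and of the stopping times}

The next lemma plays the role of \cite[Proposition 3.1]{GW}.

\begin{lemma}\label{force}
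Almost surely, $V^n\to V$ locally uniformly, and $\{t:\theta_t=0\}$ has zero Lebesgue measure.
\end{lemma}

\begin{proof}
Let $y>x_t$. The set $\eta[0,t]$ is at positive distance from $[y,\infty)$. So for large $n$ we have $x_t^n<y$, and $V_t^n\le g^n_t(y)\to g_t(y)$. Hence $\limsup V_t^n\le V_t$.

The process $V^n$ follows the Loewner equation between its jumps, and the jumps are positive. By Fatou's lemma and the bound just proved,
\[\liminf_nV_t^n\ge x_0+\int_0^t\liminf_n\frac{2}{\theta_s^n}\,ds\ge x_0+\int_0^t\frac{2\,ds}{\theta_s},\]
with the convention $2/0=\infty$. The integral is thus finite, which proves the second claim. By \eqref{Veq}, the right side is $V_t$. The convergence is locally uniform because the functions are monotone and the limit is continuous.
\end{proof}

For $M>0$, let $\sigma_M=M\wedge\inf\{t:|W_t|+|V_t|\ge M\}$. Fix $k$ and put
\[T=T_k^\eps\wedge\sigma_M,\qquad S=S_k^\eps\wedge\sigma_M .\]
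Define $T^n,S^n$ in the same way from $(W^n,V^n)$, rounded up to the next lattice step. These are stopping times for the discrete path, so its Markov property applies to them.

A continuous function has only countably many local extreme values. By Fubini's theorem, for almost every $(\eps,M)$ the following holds almost surely: $\eps$ and $2\eps$ are not local extreme values of $\theta$, and $M$ is not one of $|W|+|V|$. We only use such pairs. For them, Lemma~\ref{force} gives $T^n\to T$ and $S^n\to S$ almost surely.

\subsection{Convergence in law to one Bessel excursion}

\begin{proposition}\label{excursion}
In the filtration of $(W,V)$, the process $\theta_t-\int^t(\rho+2)\theta_s^{-1}ds$ is a local martingale on $[T_k^\eps,S_k^\eps]$, with bracket $\frac{16}3dt$.
\end{proposition}

\begin{proof}
Put
\[Z_t(w)=g_t'(w)^{1/2}\,H\big(g_t(w);W_t,V_t\big).\]
For $t\le\sigma_M$, the function $w^{1/2}Z_t(w)$ is holomorphic and bounded outside a ball that depends only on $M$, and it tends to $1$ at infinity. Fix $w=iy$ with $y$ so large that $|w^{1/2}Z_t(w)-1|<1/20$ for all $t\le\sigma_M$. Let $z=\phi^{-1}(w)$, and take medial vertices $v^n\to z$.

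Let $Z_t^n$ be the value of $\delta_n^{-1/2}F_1(v^n)$ in the slit domain at time $t$, divided by $C_1\phi'(z)^{1/2}$. Up to time $S^n$ it is a martingale. It is uniformly bounded, by Lemma~\ref{compact}.

Suppose that $T^n<S^n$, and take times $t_n\in[T^n,S^n]$ converging to some $t$. Then $\theta_t\ge\eps$. The curve $\eta[0,t]$ is at positive distance from every point of $(x_t,\infty)$. Together with Lemma~\ref{force}, this shows that the slit domains at times $t_n$ are admissible, for the maps $g_{t_n}^n\circ\phi^{\delta_n}$. By Proposition~\ref{conv}, almost surely,
\[Z_t^n=\pm Z_t(w)+o(1)\qquad\text{uniformly in }t\in[T^n,S^n].\]
The same holds after either of the two possible next steps, because one step changes the conformal data by $o(1)$. By Lemmas~\ref{compare} and~\ref{sign}, for large $n$ the sign is constant on $[T^n,S^n]$. It then equals the sign $\iota^n$ for which $\iota^nZ^n_{T^n}$ is closest to $w^{-1/2}$. This sign is determined by the discrete path at time $T^n$.

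Let $s<t$, and let $\chi$ be a bounded continuous functional of paths on $[0,s]$. Round $s$ and $t$ up to lattice steps. Optional stopping gives
\[\E\Big[\chi(W^n,V^n)\,\iota^n\big(Z^n_{(t\vee T^n)\wedge S^n}-Z^n_{(s\vee T^n)\wedge S^n}\big)\Big]=0 .\]
By dominated convergence, $Z_t(w)$ is a martingale on $[T,S]$.

This holds for all large $y$. So the coefficients of the expansion of $w^{1/2}Z_t(w)$ at infinity are martingales on $[T,S]$ as well. Write ${}_2F_1(-\frac12,\frac34;1-\nu;x)=1+A_1x+A_2x^2+\cdots$, where
\[A_1=-\frac3{8(1-\nu)}=-\frac1{\rho+2},\qquad \frac{A_2}{A_1}=\frac7{16(2-\nu)} .\]
Using $g_t(w)=w+2t/w+O(w^{-2})$, we find
\[w^{1/2}Z_t(w)=1+\frac{Y_t}{2w}+\frac{\frac38Y_t^2+A_3\theta_t^2-2t}{w^2}+O(w^{-3}),\]
with $Y_t=V_t+2A_1\theta_t$ and $A_3=A_2-A_1-\frac32A_1^2$.

Since $Y$ is a martingale and $dV_t=2\,dt/\theta_t$, the process $\theta$ is a semimartingale with drift
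\[-\frac{dt}{A_1\theta_t}=\frac{(\rho+2)\,dt}{\theta_t}.\]
Moreover $d\langle Y\rangle=4A_1^2\,d\langle\theta\rangle$. The second coefficient has no drift, so It\^o's formula gives
\[(A_2-A_1)\,d\langle\theta\rangle_t=\Big(\frac{2A_2}{A_1}-3A_1\Big)dt .\]
Now
\[A_2-A_1=\frac{3\,(25-16\nu)}{128(1-\nu)(2-\nu)},\qquad \frac{2A_2}{A_1}-3A_1=\frac{25-16\nu}{8(1-\nu)(2-\nu)} .\]
Hence $d\langle\theta\rangle_t=\frac{16}3dt$. We conclude by letting $M\to\infty$.
\end{proof}

\subsection{Convergence in law to a Bessel process}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{excursion} and Lemmas~\ref{force} and~\ref{glue}, the process $\theta/\sqrt\kappa$ is a Bessel process of dimension $2-\nu>1$. So, for a standard Brownian motion $B$,
\[\theta_t=x_0-\sqrt\kappa\,B_t+(\rho+2)\int_0^t\frac{ds}{\theta_s}.\]
Subtracting this from \eqref{Veq} shows that $(W,V)$ solves \eqref{sde}. Thus every subsequential limit $\eta$ is an $\SLE_\kappa(\rho)$. Tightness and the uniform convergence of $(\phi^\delta)^{-1}$ give the convergence of $\gamma^\delta$ in $\Omega$.
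\end{proof}

\section{The crossing formula and further questions}

\subsection{On the Cardy--Carleson formula}

The continuum computation below is of the type introduced by Dub\'edat \cite{Dub}.

\begin{proof}[Proof of Corollary~\ref{cardy}]
By monotonicity we may assume that $x\neq b,c$. Let $y=\phi(x)>x_0$, and put $\xi_t=\theta_t/(g_t(y)-W_t)$. Until $\eta$ hits $[x_0,\infty)$, It\^o's formula and \eqref{sde} show that
\[\int_0^{\xi_t}s^{\nu-1}(1-s)^{-1/4-\nu}\,ds\]
is a bounded martingale. The hitting time is finite, since the Bessel dimension is less than $2$. At that time $\xi$ tends to $0$ if the hitting point is smaller than $y$, and to $1$ if it is larger, as in \cite[Section 6.7]{Law}.

Hence the hitting point has density proportional to $w^{-3/4}(w-x_0)^{-1/4-\nu}$ on $(x_0,\infty)$. This is the derivative of the Schwarz--Christoffel map onto a triangle with angles $\pi/4$, $\pi(3/4-\nu)$, $\pi\nu$ at $A,B,C$. So the image of the hitting point is uniform on $BC$. By the law of sines,
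\[\frac{|AC|}{|AB|}=\frac{\sin\pi(3/4-\nu)}{\sin\pi\nu}=\frac{1+\cot\pi\nu}{\sqrt2}=\frac{\qb}{\sqrt2}.\]

The discrete crossing event says that $\gamma^\delta$ visits a pin of $(b^\delta x^\delta)$. By Theorem~\ref{main}, the upper limit of its probability is at most $\PP[\eta\text{ hits }[x_0,y]]$.

For the lower limit, fix a compact subarc $J$ of the open arc $(bx)$. Stop $\gamma^\delta$ when it first comes within distance $r$ of $J$, and suppose that it has not yet visited a pin of $(b^\delta x^\delta)$. Consider the circles around the closest point of $J$, with dyadic radii between $2r$ and a constant depending on $J$. Follow each circle from the weighted arc, on the side of $c$, until it meets $\gamma^\delta$. These arcs cut out at least $c\log(1/r)$ disjoint quads. Each quad joins $(b^\delta x^\delta)$ to the wired side of $\gamma^\delta$ at bounded extremal distance. By Lemma~\ref{compare} and Theorem~\ref{inputs}(a), one of them has an open crossing with probability $1-O(r^{c'})$, for some $c'>0$.

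Let $\delta\to0$, then $r\to0$, and then let $J$ increase to $(bx)$. The lower limit is at least $\PP[\eta\text{ hits }(x_0,y)]$. The two bounds agree, because $\eta$ misses $x_0$ and $y$.
\end{proof}

\subsection{On other weights and other boundaries}

The prediction of \cite{JS} is wider than Theorem~\ref{main}, and we indicate where each restriction was used.
\begin{enumerate}
\item[(a)] Lemma~\ref{local} holds for every $\qb>0$, apart from the constant in \eqref{defect}. The assumption $\qb\in[1,2]$ gives the comparison of Lemma~\ref{compare} and the bounds on the multipliers. We expect the formula for $\rho$ to hold for all $\qb>0$. It would then cover the whole range $(-4/3,2/3)$ of the boundary conformal loop ensembles with $\kappa=16/3$.
\item[(b)] The shape of the weighted arc matters only for the boundary condition of Lemma~\ref{flat}, where all pins of a segment have the same reference angles. We do not know how to treat a general lattice approximation of that arc.
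\item[(c)] The bulk weight $2$ is needed for \eqref{defect} and for the results quoted in Theorems~\ref{inputs} and~\ref{CSthm}.
\end{enumerate}
Finally, we have treated one interface. The joint convergence of all boundary-touching loops to the ensemble of \cite{MSW} is not proved here.

\end{document}
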